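\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\kk}{\mathsf{k}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\sign}{sign}
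\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\EL}{EL}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title[Classification of Leavitt path algebras]{Classification of Leavitt path algebras: infinite graphs and the sign of the determinant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the algebraic Kirchberg-Phillips theorem, over any field, for all purely infinite simple Leavitt path algebras of countable graphs that are not Morita equivalent to the algebra of a finite graph. Over a number field, $K_0$ and $K_6$ therefore classify these algebras with no restriction on the number of vertices. For finite graphs we prove that $\det(I-A_E)$ is an invariant of the complex Leavitt path $*$-algebra. Thus $L_2$ and its Cuntz splice are not $*$-isomorphic over $\C$, and all purely infinite simple complex Leavitt path algebras of countable graphs are classified up to stable $*$-isomorphism. We also show that a Morita equivalence of rings that changed the determinant, over any field, would disprove the Cartan determinant conjecture.
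\end{abstract}

\maketitle

\section{Introduction}

By the Kirchberg-Phillips theorem \cite{Phi}, two purely infinite simple $C^*$-algebras of countable graphs are Morita equivalent exactly when their topological $K$-groups agree. Whether Leavitt path algebras obey the same rule is known as the algebraic Kirchberg-Phillips question; see \cite{CH} for a survey. The analytic proof takes limits that are unavailable in algebra, and the known algebraic classifications up to Morita equivalence rest instead on moves from symbolic dynamics.

For a finite graph $E$, Abrams, Louly, Pardo, and Smith \cite[Theorem~1.25]{ALPS} deduced from Franks' theorem \cite{Fr} that $K_0$ and $\det(I-A_E)$ determine a purely infinite simple $L_\kk(E)$ up to Morita equivalence. For graphs with finitely many vertices and infinitely many edges, Ruiz and Tomforde \cite[Theorem~7.4]{RT}, following S\o rensen \cite{So}, proved that $K_0$ and the number of singular vertices form a complete invariant. Gabe, Ruiz, Tomforde, and Whalen \cite[Theorem~8.12]{GRTW} showed that over a number field this invariant may be replaced by $(K_0,K_6)$. Corti\~nas and Montero \cite{CM} later expressed it through bivariant $K$-theory over any field. All of these classifications require a finite vertex set, which leads to our first question.

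\medskip
\noindent\textbf{Question~1:} Does $K$-theory classify purely infinite simple Leavitt path algebras when infinitely many vertices are allowed?
\medskip

For finite graphs the issue is the sign of the determinant, which the $C^*$-algebra forgets. The test case consists of the Leavitt algebra $L_2$ and its Cuntz splice $L_{2-}$, which have trivial $K$-theory and determinants $-1$ and $1$. Johansen and S\o rensen \cite{JS} proved that they are not $*$-isomorphic over $\Z$, and Carlsen, Ruiz, and Sims \cite{CRS} proved the stable version. These results depend on $*$-isomorphisms over $\Z$ preserving the diagonal subalgebra, which fails over $\C$. Recently Bilich and Dor-On \cite{BD} showed that the \emph{graded} Morita equivalence class remembers $A_E$ up to strong shift equivalence. We ask what survives when neither the diagonal nor the grading is preserved.

\medskip
\noindent\textbf{Question~2:} Is $\det(I-A_E)$ determined by the algebra $L_\kk(E)$, or at least by the $*$-algebra $L_\C(E)$?
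\medskip

The paper proceeds as follows. Section~2 divides purely infinite simple graphs into those of \emph{finite type} and \emph{infinite type}, according to the number of edges lying on cycles. Section~3 develops moves that alter infinitely many vertices at once. In Section~4 we answer Question~1 for infinite type: over any field, two such Leavitt path algebras are Morita equivalent if and only if their graph $C^*$-algebras are (Theorem~\ref{infinite-thm} and Corollary~\ref{KP-cor}). The sign disappears because it lives in $K_1(\Z)$, while the ring of infinite row-finite matrices has trivial $K_1$. As a consequence, the $(K_0,K_6)$ classification of \cite{GRTW} holds for every graph of infinite type (Theorem~\ref{number-field-thm}).

Sections~5--7 concern finite type. In Section~5 we show that any Morita equivalence comes from a bimodule over the two path algebras. In Section~6 we use this to answer Question~2 affirmatively for $*$-algebras, which completes the classification over $\C$ up to stable $*$-isomorphism (Theorem~\ref{complete-thm}). We do not settle Question~2 for algebras without involution. However, in Section~7 we prove that a negative answer over any field would produce a finite-dimensional algebra of finite global dimension with Cartan determinant $-1$ (Theorem~\ref{cartan-thm}). The Cartan determinant conjecture \cite{Za}, which is open \cite{LSZ}, says that no such algebra exists.

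\section{Preliminaries}

We follow the graph conventions of \cite{GRTW}; in particular $\N=\{1,2,\ldots\}$, $\Z^+=\N\cup\{0\}$, and $A_E(v,w)$ counts the edges from $v$ to $w$. The field $\kk$ carries an involution, possibly the identity, and $\C$ always carries complex conjugation. Then $L_\kk(E)$ is a $*$-algebra. Two $*$-algebras $L$ and $L'$ are \emph{stably $*$-isomorphic} if $M_\infty(L)\cong M_\infty(L')$ as $*$-algebras.

\medskip
\noindent\textbf{Standing Assumption:} Every graph has countably many vertices and edges.
\medskip

Call $E$ \emph{purely infinite simple} if $L_\kk(E)$ is. This means that $E$ has a cycle, is cofinal, satisfies Condition~(L), and every vertex connects to every singular vertex. The \emph{core} $E_c$ of such a graph consists of the vertices and edges lying on cycles. The core is strongly connected, and it is \emph{nontrivial}, meaning that some vertex emits two of its edges. No edge leaves the core, it contains all singular vertices, and every infinite path enters it.

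\begin{definition}
A purely infinite simple graph has \emph{finite type} if its core is a finite graph, and \emph{infinite type} otherwise. For finite type we put $\Delta(E):=\det(I-A_{E_c})$.
\end{definition}

If $E$ is finite, then $\Delta(E)=\det(I-A_E)$. The graphs classified in \cite{RT,GRTW}, which are simple with finitely many vertices and infinitely many edges, all have infinite type.

Let $\Theta_E$ be the transpose of the matrix formed by the rows of $A_E-I$ at regular vertices. By \cite[Theorem~3.1]{GRTW} there is an exact sequence
\begin{equation}\label{les}
K_n(\kk)^{E^0_{\rm reg}}\xrightarrow{\Theta_E}K_n(\kk)^{E^0}\to K_n(L_\kk(E))\to K_{n-1}(\kk)^{E^0_{\rm reg}}\xrightarrow{\Theta_E}K_{n-1}(\kk)^{E^0},
\end{equation}
in which exponents denote direct sums. Let $\kappa(E)\in\Z^+\cup\{\infty\}$ be the rank of the kernel of $\Theta_E$ over $\Z$. This kernel is a free abelian group. It is isomorphic to $K_1^{\rm top}(C^*(E))$, and $K_0^{\rm top}(C^*(E))\cong\coker\Theta_E\cong K_0(L_\kk(E))$ \cite{DT}.

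\begin{lemma}\label{invariants-lem}
Let $E$ and $F$ be purely infinite simple. If $L_\kk(E)$ and $L_\kk(F)$ are Morita equivalent as rings, then they are Morita equivalent as $\kk$-algebras, $\kappa(E)=\kappa(F)$, and $E$ and $F$ have the same type.
\end{lemma}

\begin{proof}
A corner $vL_\kk(E)v$ remains simple under every field extension, so its center is $\kk$. The equivalence therefore induces an automorphism of $\kk$, which we cancel by letting its inverse act on the coefficients of $L_\kk(F)$. We may now extend scalars to the algebraic closure $\bar\kk$. By \eqref{les}, $K_1(L_{\bar\kk}(E))$ is the sum of a divisible group and a free group of rank $\kappa(E)$. Hence $\kappa(E)=\kappa(F)$.

Finite generation is a Morita invariant of unital $\kk$-algebras. For finite type, the corner $L_\kk(E_c)$ is finitely generated. For infinite type, take $v\in E_c^0$. Any finite subset of $vL_\kk(E)v$ can be written without using some edge $e$ of the core. In the $\Z$-grading that counts occurrences of $e$, this subset has degree $0$, while a closed path at $v$ through $e$ does not. So $vL_\kk(E)v$ is not finitely generated.
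\end{proof}

Let $\cC(E)$ be the category whose objects are finite lists of projections $v-\sum_{e\in T}ee^*$, with $T\subseteq s^{-1}(v)$ finite. A morphism from $(p_j)$ to $(q_i)$ is a matrix with entries in $q_iL_\kk(E)p_j$. We write $E\approx F$ if there is a $\kk$-linear fully faithful $*$-functor $\cC(E)\to\cC(F)$ whose image contains every object up to unitary isomorphism. This is an equivalence relation, and such a functor induces an isomorphism of $K_0$-groups.

Suppose $E$ is purely infinite simple. By K\"onig's lemma each vertex is unitarily isomorphic to a list of core vertices, so $E\approx E_c$. The corner embedding of \cite[Theorem~5.2]{AA} likewise shows that $E$ is equivalent to its desingularization: the $j$th vertex on the tail at $v$ is unitarily isomorphic to $v-\sum_{i\le j}e_ie_i^*$, where $s^{-1}(v)=\{e_1,e_2,\ldots\}$.

\begin{lemma}\label{iso-lem}
Let $E$ and $F$ be purely infinite simple, and suppose $E\approx F$ by a functor inducing $\phi$ on $K_0$. Then $L_\kk(E)$ and $L_\kk(F)$ are stably $*$-isomorphic. They are $*$-isomorphic if both are nonunital, or if both are unital and $\phi[1]=[1]$.
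\end{lemma}

\begin{proof}
For a row-finite graph, the monoid of finitely generated projective modules is presented by the vertices and the relations $v=\sum_{s(e)=v}r(e)$ \cite[Theorem~3.5]{AMP}, and each relation is implemented by a unitary. For a purely infinite simple ring, the nonzero elements of this monoid form the group $K_0$ \cite{AGP}. After desingularizing, we see that each element of $K_0(L_\kk(F))$ is represented by a nonzero object of $\cC(F)$, unique up to unitary isomorphism. This proves the unital assertion.

In the other cases, the two algebras are the algebras of finite matrices over two infinite sequences $(x_i)$ and $(y_i)$ of nonzero objects of $\cC(F)$. Choose nonzero objects $z_i$ recursively, with unitary isomorphisms $x_1\cong z_1$, $y_i\cong z_{2i-1}\oplus z_{2i}$, and $x_{i+1}\cong z_{2i}\oplus z_{2i+1}$. Both algebras are $*$-isomorphic to the algebra of finite matrices over $(z_i)$.
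\end{proof}

\section{Moves on Infinite Graphs}

In this section a \emph{vertex matrix} is a row-finite matrix $A$ over $\Z^+$ with no zero row, indexed by a countable set $V$. We identify $A$ with its graph, write $A_v$ for its $v$th row, and regard finitely supported vectors over $\Z^+$ as lists of vertices. The Leavitt relations say that $\cC(A)$ is, up to equivalence, the universal additive $*$-category over $\kk$ containing objects $v\in V$ and unitaries $u_v:A_v\to v$. Adjoining to such a presentation new objects, each with a unitary from a list of old objects, does not change the equivalence class.

For $Y\subseteq V$, let $\sim_Y$ be the additive congruence on vectors generated by $y\sim_Y A_y$ for $y\in Y$.

\begin{lemma}\label{moves-lem}
Let $A$ and $A'$ be vertex matrices. Then $A\approx A'$ in each of the following cases.
\begin{itemize}
\item[(a)] $A'$ is obtained by adding new vertices $x$, whose rows are supported on old vertices, and replacing some summands $A'_x$ of the old rows by $x$.
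\item[(b)] There is $h:V\to\Z^+$ with $A'_v\sim_{\{y\,:\,h(y)<h(v)\}}A_v$ for every $v$.
\item[(c)] $A'-I=(A-I)(I+Q)$, where $Q\ge0$ is supported on $X\times(V\setminus X)$ for some $X\subseteq V$, and $A-Q$ is a vertex matrix.
\end{itemize}
The functor fixes the vertices of $A$ in {\rm(a)} and {\rm(b)}, and sends $x$ to $x(I+Q)$ in {\rm(c)}.
\end{lemma}

\begin{proof}
For (a), adjoin the objects $x$ and compose each $u_v$ with the new unitaries.

For (b), the congruence provides a unitary $w_v:A'_v\to A_v$ built from permutations and the $u_y^{\pm1}$ with $h(y)<h(v)$. The substitution $u'_v=u_vw_v$ can be solved for the $u_v$ by induction on $h(v)$. Thus both categories have the same universal property.

For (c), adjoin for each $v\in X$ an object $v'$ and a unitary $A_v-Q_v\to v'$. Then $u_v$ may be rewritten as a unitary $v'+Q_v\to v$, which we use to eliminate the object $v$. After renaming $v'$ as $v$, what remains is the presentation for $(A-Q)(I+Q)$. This matrix equals $A'$ because $Q^2=0$.
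\end{proof}

A special case of (a) is \emph{rerouting}: some edges with range $w$ are redirected to a new vertex, which emits a single edge to $w$.

\begin{lemma}\label{pump-lem}
Let $Y$ be the vertex set of a nontrivial strongly connected subgraph. Suppose the vector $x$ involves a vertex of $Y$, and the vector $z$ is supported on vertices that receive an edge from $Y$. Then $x\sim_Yx'$ for some $x'\ge z$.
\end{lemma}

\begin{proof}
Let $b$ emit two edges of the subgraph. Applying the relations along paths in $Y$, we can make $x$ involve $b$, and we can replace $b$ by a vector that dominates $2b$. So we can produce arbitrarily many copies of $b$, and then move each copy along a path to a prescribed vertex in the support of $z$.
\end{proof}

\begin{proposition}\label{large-prop}
Let $E$ have infinite type, and let $D$ be any row-finite $\N\times\N$ matrix over $\Z^+$. Then $E\approx A$ for some vertex matrix $A\ge I+D$ indexed by $\N$.
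\end{proposition}

\begin{proof}
By passing to the core and desingularizing, we may assume that $E$ is row-finite and strongly connected, with infinitely many vertices.

\smallskip\noindent\underline{Step 1}: We create infinitely many pairs of parallel edges. Choose a finite nontrivial strongly connected subgraph $G_0$. Obtain $G_n$ from $G_{n-1}$ by adjoining a closed path that starts in $G_{n-1}$ and visits a vertex outside it, and let $e_n$ be an edge along which this path re-enters $G_{n-1}$. Reroute each $e_n$ through a new vertex $x_n$. Put $h(x_n)=n$, and put $h=0$ on old vertices. All vertices of the subdivided $G_{n-1}$ have $h<n$. By Lemma~\ref{pump-lem} and Lemma~\ref{moves-lem}(b), we may simultaneously replace the row of each $x_n$ by a vector that dominates $2r(e_n)$. The graph stays strongly connected.

\smallskip\noindent\underline{Step 2}: For each $n$, reroute one edge from $x_n$ to $r(e_n)$ through a further new vertex. Let $X$ be the set of these vertices and $Y$ its complement, and enumerate $X\cup Y$ by $\N$. Then $Y$ spans a nontrivial strongly connected subgraph from which every vertex receives an edge. Taking $h=0$ on $Y$ and $h=1$ on $X$, we may make the rows in $X$ dominate any prescribed vectors. Make them dominate the corresponding rows of $I+D$. Since $X$ is infinite, we can also arrange that $X$ spans a nontrivial strongly connected subgraph from which every vertex receives an edge.

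\smallskip\noindent\underline{Step 3}: Let $h(v)$ be the length of a shortest path from $v$ to $X$. For $y\in Y$, relations at vertices with $h<h(y)$ turn the row of $y$ into a vector involving $X$. By Lemma~\ref{pump-lem}, relations at $X$ then make it dominate the $y$th row of $I+D$. Apply Lemma~\ref{moves-lem}(b) once more.
\end{proof}

\section{Classification for Graphs of Infinite Type}

\subsection{Elementary equivalence}

We prove an analogue of Franks' theorem \cite{Fr} in which the integers are replaced by the ring $\cR$ of row-finite $\N\times\N$ integer matrices. This ring acts on the right of $\cF:=\bigoplus_\N\Z$ and is ordered entrywise. The elementary group $\EL_n(\cR)$ is generated by the block matrices $1+re_{ij}$ with $i\ne j$ and $r\ge0$.

Let $D_1$ and $D_2$ be block diagonal with blocks $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, placed on the pairs $\{1,2\},\{3,4\},\ldots$ and on the pairs $\{2,3\},\{4,5\},\ldots$ respectively, with $D_2(1,1)=1$. Then $D:=D_1D_2$ is a unit of $\cR$, is irreducible, and satisfies $D\ge1$. Call $M\in M_n(\cR)$ \emph{large} if each of its blocks dominates $D$. Write $M\simeq M'$ when $I+M\approx I+M'$. We identify the $K_0$-group of the graph $I+M$ with $\coker M=\cF^n/\cF^nM$.

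\begin{lemma}\label{add-lem}
Let $M\in M_n(\cR)$ with $I+M$ a vertex matrix, and let $U=1+re_{ij}$ with $i\ne j$ and $r\ge0$.
\begin{itemize}
\item[(i)] If block row $j$ of $M$ is nonnegative, $M_{jj}$ is irreducible, and $M_{ij}$ has no zero row, then $M\simeq UM$, inducing the identity on cokernels.
\item[(ii)] If $M$ is large, then $M\simeq MU$, inducing $[x]\mapsto[xU]$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $Y$ be the $j$th block of vertices, let $y\in Y$, and let $x$ involve $y_0\in Y$. Choose a path $y_0,y_1,\ldots,y_t=y$ in the graph of $M_{jj}$, and put $z=M_{y_0}+\cdots+M_{y_{t-1}}$. Then
$$x\sim_Yx+z\sim_Yx+z+M_y\sim_Yx+M_y.$$
So (i) follows from Lemma~\ref{moves-lem}(b), with $h$ the indicator function of block $i$. For (ii), note that $(UM)_{ij}\ge r$. Lemma~\ref{moves-lem}(c) and part (i) give $M\simeq UM\simeq UMU\simeq MU$.
\end{proof}

Let $M\in M_n(\cR)$ be large. Write $\mathbf 1$ for the column of $n$ identity blocks, and let $c=(0,\ldots,0,1)$. Rerouting edges into block $n$ through a new block of vertices gives
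$$M\simeq\begin{pmatrix}M-\mathbf1c&\mathbf1\\c&-1\end{pmatrix}
=\begin{pmatrix}1&-\mathbf1\\0&1\end{pmatrix}\begin{pmatrix}M&0\\0&-1\end{pmatrix}\begin{pmatrix}1&0\\-c&1\end{pmatrix}.$$
Add $D+1$ times block row $n$ to the last block row, and then add the last block row to each of the others. Lemma~\ref{add-lem}(i) permits these operations. The result is a large matrix $M^+$ whose last diagonal block is $D$, and
\begin{equation}\label{stab}
M\simeq M^+,\qquad M^+=U_0\,(M\oplus-1)\,V_0,
\end{equation}
where $U_0$ and $V_0$ are elementary and $V_0$ fixes $\cF^n\oplus0$. The induced map on cokernels is $[x]\mapsto[(x,0)]$.

\begin{proposition}\label{franks-prop}
If $M,M'\in M_n(\cR)$ are large and $M'=UMV$ with $U,V\in\EL_n(\cR)$, then $M\simeq M'$, inducing $[x]\mapsto[xV]$.
\end{proposition}

\begin{proof}
For any $N\in M_n(\cR)$, define a \emph{model} of $N$ to be a large matrix of the form
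$$N(P,Q):=\begin{pmatrix}N+PDQ&PD\\DQ&D\end{pmatrix},$$
where $P$ is a column and $Q$ is a row over $\cR$. Equivalently, a model is a large matrix with last diagonal block $D$ and Schur complement $N$. Its cokernel is identified with $\coker N$ by $[x]\mapsto[(x,0)]$. Models exist: take $Q=(1,\ldots,1)$ and $P_i=D+\sum_j|N_{ij}|$.

Increasing $P$ or $Q$ adds nonnegative multiples of the last block row or column to the others. Any two pairs $(P,Q)$ have a common upper bound. So by Lemma~\ref{add-lem} all models of $N$ are equivalent, compatibly with the identification of cokernels. If $W=1+re_{ij}$ with $r\ge0$, then multiplying a model of $N$ by $W\oplus1$ on the left or right gives an equivalent model of $WN$ or $NW$. Hence models of $N$ and $U'NV$ are equivalent for all $U',V\in\EL_n(\cR)$, by a functor inducing $[x]\mapsto[xV]$.

A direct computation shows that the Schur complement of $M^+$ is $\delta M$, where $\delta=1-\mathbf1(1+D^{-1})c$. The matrix $\delta$ is triangular with diagonal $(1,\ldots,1,-D^{-1})$, so it is invertible and normalizes $\EL_n(\cR)$. Thus $M^+$ and $M'^+$ are models of $\delta M$ and $(\delta U\delta^{-1})\delta MV$, and $M\simeq M^+\simeq M'^+\simeq M'$.
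\end{proof}

The next lemma is the classical Eilenberg swindle.

\begin{lemma}\label{swindle-lem}
If $g\in\GL_2(\cR)$, then $g\oplus1\oplus1\in\EL_4(\cR)$.
\end{lemma}

\begin{proof}
Identify each of the last two copies of $\cF$ with $\bigoplus_\N\cF^2$, and let $\gamma=g\oplus g\oplus\cdots$. Then
$$\diag(g,1,1)=\diag(g,\gamma,\gamma^{-1})\diag(1,\gamma^{-1},\gamma).$$
Since $g\oplus\gamma$ is conjugate to $\gamma$, each factor has the form $\eta\oplus\eta^{-1}$ on two disjoint groups of blocks. Whitehead's lemma writes it as a product of block unitriangular matrices, and these lie in $\EL_4(\cR)$.
\end{proof}

\subsection{The classification theorem}

\begin{theorem}\label{infinite-thm}
Let $\kk$ be any field, and let $E$ and $F$ be purely infinite simple graphs of infinite type with $\kappa(E)=\kappa(F)$. Then every isomorphism $\phi:K_0(L_\kk(E))\to K_0(L_\kk(F))$ is induced by an equivalence $E\approx F$.
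\end{theorem}

\begin{proof}
By Proposition~\ref{large-prop} and Lemma~\ref{invariants-lem}, we may assume that the graphs are $I+M$ and $I+M'$ with $M,M'\in\cR$ large. Choose $f,g\in\cR$ lifting $\phi$ and $\phi^{-1}$. The automorphism
$$V:(x,y)\mapsto\bigl(y+(x-yg)f,\;x-yg\bigr)$$
of $\cF^2$ produces a first coordinate whose class is $\phi[x]$. So it carries $\cF M\oplus\cF$ onto $\cF M'\oplus\cF$ and induces $\phi$.

Now $(M\oplus-1)V$ and $M'\oplus-1$ map $\cF^2$ onto the same free abelian group, and both kernels are free of rank $\kappa(E)$. Splitting these two surjections gives $U\in\GL_2(\cR)$ with $M'\oplus-1=U(M\oplus-1)V$. By Lemma~\ref{swindle-lem} and \eqref{stab}, the large matrices $M^{+++}$ and $M'^{+++}$ differ by left and right multiplication by elements of $\EL_4(\cR)$, and the induced map on cokernels is $\phi$. Proposition~\ref{franks-prop} completes the proof.
\end{proof}

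\begin{corollary}\label{KP-cor}
Let $\kk$ be any field, and let $E$ and $F$ be purely infinite simple of infinite type. The following are equivalent:
\begin{itemize}
\item[(i)] $L_\kk(E)$ is Morita equivalent to $L_\kk(F)$.
\item[(ii)] $L_\kk(E)$ is stably $*$-isomorphic to $L_\kk(F)$.
\item[(iii)] $K_0(L_\kk(E))\cong K_0(L_\kk(F))$ and $\kappa(E)=\kappa(F)$.
\item[(iv)] $C^*(E)$ is Morita equivalent to $C^*(F)$.
\end{itemize}
When these hold, $L_\kk(E)$ and $L_\kk(F)$ are $*$-isomorphic if both are nonunital, or if both are unital and some isomorphism of the $K_0$-groups preserves $[1]$.
\end{corollary}

\begin{proof}
Lemma~\ref{invariants-lem} gives (i)$\implies$(iii). Theorem~\ref{infinite-thm} and Lemma~\ref{iso-lem} give (iii)$\implies$(ii) and the last assertion, and (ii)$\implies$(i) is clear. The equivalence of (iii) and (iv) is the Kirchberg-Phillips theorem.
\end{proof}

\subsection{Number Fields}

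We recover $\kappa(E)$ from the algebraic $K$-groups by the rank method of \cite[\S8]{GRTW}.

\begin{theorem}\label{number-field-thm}
Suppose that either
\begin{itemize}
\item[(a)] $K_n(\kk)$ is torsion and $0<\rank K_{n-1}(\kk)<\infty$, or
\item[(b)] $n=1$ and $\Hom(\kk^\times,\Z)=0$.
\end{itemize}
Then $(K_0,K_n)$ is a complete Morita equivalence invariant for the algebras $L_\kk(E)$ with $E$ purely infinite simple of infinite type. In particular, $(K_0,K_6)$ is such an invariant over every number field.
\end{theorem}

\begin{proof}
In case (a), tensoring \eqref{les} with $\Q$ gives
$$\rank K_n(L_\kk(E))=\kappa(E)\cdot\rank K_{n-1}(\kk).$$
In case (b), \eqref{les} shows that $K_1(L_\kk(E))$, modulo the common kernel of its homomorphisms to $\Z$, is free of rank $\kappa(E)$. In both cases Corollary~\ref{KP-cor} applies. For a number field with $r_1$ real and $r_2$ complex places, Borel's theorem \cite[Theorem~8.11]{GRTW} says that $K_6(\kk)$ is torsion and $\rank K_5(\kk)=r_1+r_2$.
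\end{proof}

\section{Path Algebras inside Morita Equivalent Leavitt Path Algebras}

Throughout this section $E$ and $F$ are finite, nontrivial, strongly connected graphs. Write $L_E:=L_\kk(E)$. Let $R_E$, $S_E$, and $\ell_E$ be the spans of the paths, the ghost paths, and the vertices, where paths of length $0$ are included. Let $I_E$ be the ideal of $R_E$ generated by the edges. The algebra $R_E$ is hereditary, and its finitely generated projective left modules are sums of modules $R_Ev$ \cite[\S1]{AB}. We use the following consequences of the relations, together with their adjoints:
\begin{equation}\label{deep}
\sum_{|\alpha|=n}\alpha\alpha^*=1,\qquad aI_E^n\subseteq I_E^{n-c}\quad\text{for $a\in L_E$ and $n\ge c=c(a)$.}
\end{equation}
In particular $aR_E$ lies in $R_E$ plus a finite-dimensional space. Moreover, $L_E$ is the increasing union of the projective left $R_E$-modules $\bigoplus_{|\alpha|=n}R_E\alpha^*$. So it is flat on the left, and $L_E\otimes_{R_E}L_E=L_E$.

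A $\kk$-linear Morita equivalence is given by a unital algebra $\cL$ with full idempotents $p$ and $q=1-p$ such that $p\cL p=L_E$ and $q\cL q=L_F$. Put $P=q\cL p$. By the description of projective modules in the proof of Lemma~\ref{iso-lem}, the right $L_E$-module $P$ is a finite sum of modules $wL_E$ in which every $w\in E^0$ occurs. Fix such a decomposition, with generators $\xi_a$. Then $P$ consists of columns over $L_E$, and $L_F=\End(P)$ consists of matrices over $L_E$.

In this section \emph{degree} refers to the gradings that $P$ and $L_F$ inherit from $L_E$. For $j\ge0$, let $P_j\subseteq P$ and $T_j\subseteq L_F$ consist of the elements whose entries are combinations of $E$-paths of length $j$. Define $T_{-j}$ using ghost paths, and put $T=\bigoplus_{j\ge0}T_j$. Since every vertex occurs, $T_iT_j=T_{i+j}$ and $1\in T_jT_{-j}$ for $i,j\ge0$.

\begin{lemma}\label{ends-lem}
For every sufficiently long path $\nu$ in $F$, all homogeneous components of $\nu^*$ have negative degree, and all those of $\nu$ have positive degree.
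\end{lemma}

\begin{proof}
We first show that $T\cap S_F$ is finite-dimensional. By pure infiniteness, for each $v\in F^0$ there are $x_v,y_v\in L_F$ with $x_vvy_v=1$. Choose $n$ such that $x_vvT_{\ge n}\subseteq T_{\ge1}$ for all $v$. If the claim fails, there is a nonzero $b\in T_{\ge n}\cap S_F$. Choose $v$ with $vb\ne0$, and put $b'=x_vvb\in T_{\ge1}$.

Suppose $ab'=0$. For all long paths $\nu$ in $F$, the element $\nu^*ax_vv$ lies in $S_Fv$ and annihilates $vb$. A product of nonzero elements of $S_Fv$ and $vS_F$ is nonzero, as one sees from their longest terms. So $\nu^*ax_vv=0$ for all long $\nu$, whence $ax_vv=0$ and $a=0$. Thus right multiplication by $b'$ is injective. But it maps $T_0+\cdots+T_{-j}$ into $T_0+\cdots+T_{-(j-1)}$ plus a finite-dimensional space independent of $j$. This bounds $\dim T_{-j}$, which is impossible since $E$ is nontrivial. The claim follows.

By \eqref{deep} there is a finite-dimensional space $W$ with $S_FT_1\subseteq S_F+W$. By induction,
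$$S_FT_j\subseteq S_F+\sum_{0\le i<j}WT_i\qquad(j\ge1).$$
Since $T$ has finite codimension in $T+WT$, the claim shows that $Z:=S_F\cap(T+WT)$ is finite-dimensional. Let $c\ge0$ be an upper bound for the degrees occurring in $W+Z$. For all sufficiently long $\nu$ we have $\nu^*T_c\subseteq S_F$. For such $\nu$ and all large $j$,
$$\nu^*T_{c+j}\subseteq T\cap S_FT_j\subseteq Z+\sum_{0\le i<j}WT_i.$$
Only degrees less than $c+j$ occur on the right. So each component of $\nu^*$ of nonnegative degree annihilates $T_{c+j}$, and is therefore zero. The assertion about $\nu$ follows by the same argument in the opposite algebra, with paths and ghost paths interchanged in both graphs.
\end{proof}

\begin{proposition}\label{bimodule-prop}
Let $\Sigma\subseteq p\cL q$ be finite. For all large $n$, the $R_F$--$R_E$-bimodule $N:=R_FP_{\ge n}$ has the following properties.
\begin{itemize}
\item[(i)] $P_{\ge n}\subseteq N\subseteq P_{\ge0}$ and $\Sigma N\subseteq R_E$.
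\item[(ii)] $N$ is finitely generated and projective on each side, and multiplication $N\otimes_{R_E}L_E\to P$ is bijective.
\item[(iii)] $I_F^tN\subseteq NI_E$ and $NI_E^t\subseteq I_FN$ for some $t$.
\end{itemize}
\end{proposition}

\begin{proof}
Fix a length $m\ge1$ to which Lemma~\ref{ends-lem} applies. By \eqref{deep}, there is $c$ such that for all large $j$ we have $\nu P_j\subseteq P_{\ge j+1}$ when $|\nu|=m$, and $\nu P_j\subseteq P_{\ge j-c}$ when $|\nu|<m$. Hence for large $n$,
$$I_F^tN\subseteq P_{\ge n-c+\lfloor t/m\rfloor}\qquad(t\ge0).$$
This gives (i), since the elements of $\Sigma$ act on $P$ as rows over $L_E$. It also gives the first half of (iii). By (i), $N$ is a finitely generated projective right module and $NL_E=P$. Flatness gives $N\otimes_{R_E}L_E\cong P$.

For large $j$ and $|\nu|=m$, Lemma~\ref{ends-lem} gives $\nu^*P_j\subseteq P_n+\cdots+P_{j-1}$. Therefore
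$$P_j\subseteq\sum_{|\nu|=m}\nu\,(P_n+\cdots+P_{j-1}).$$
This proves the second half of (iii), and shows that $N$ is finitely generated on the left. Finally, $P$ embeds in a free left $L_F$-module, which is a directed union of projective $R_F$-modules. As $R_F$ is hereditary, $N$ is projective on the left.
\end{proof}

\section{The Sign of the Determinant over the Complex Numbers}

The Hochschild homology of $L_\C(E)$ is computed by a single operator, which is $I-A_E$ on the vertices and which also acts on the closed paths and on their adjoints (compare \cite{AC}). The involution pairs the last two parts, so together they should contribute a positive factor to the determinant. We first make this precise.

\subsection{Polarized spaces}

\begin{definition}
A \emph{polarized space} is a complex vector space $H$ with a conjugate-linear involution and a decomposition $H=H^+\oplus H^0\oplus(H^+)^*$, where $H^0=(H^0)^*$ is finite-dimensional. A \emph{morphism} $f:H\to H'$ is a linear map commuting with the involutions such that $f(H^+)$ lies in $H'^+$ plus a finite-dimensional space.
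\end{definition}

The endomorphisms of $H$ form a real algebra. Using $x\mapsto x+x^*$, identify the self-adjoint part of $H$ with the real vector space $H^0_{\rm sa}\oplus H^+$. On this space an endomorphism $f$ agrees, up to finite rank, with a complex-linear operator on $H^+$. If $f$ is an automorphism, that operator is Fredholm of index $0$, so we may take it to be an invertible operator $g$. Put
$$\sign f:=\sign\det\nolimits_\R\bigl(f\circ(1\oplus g)^{-1}\bigr).$$
The determinant is defined because the operator is a finite-rank perturbation of the identity. Invertible complex matrices have positive real determinant, so the choice of $g$ is immaterial. It follows that $\sign$ is multiplicative and that $\sign(f\oplus1)=\sign f$. Unipotent automorphisms are squares, so they have sign $1$. This is an algebraic version of the invariant separating the two components of the restricted orthogonal group \cite[Chapter~12]{PrS}.

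\begin{lemma}\label{homotopy-lem}
If $V(z)$ is a unit of $\End(H)[z]$, then $\sign V(1)=\sign V(0)$.
\end{lemma}

\begin{proof}
We use Higman's linearization \cite[Chapter~XII, \S5]{Bass}. After adding identity blocks and multiplying by elementary matrices, $V(0)^{-1}V(z)$ becomes $1+zW$ with $W$ nilpotent. Now put $z=1$.
\end{proof}

Let $d$ be an endomorphism of $H$, and let $\beta:\ker d\to\coker d$ be a linear isomorphism. Suppose there are endomorphisms $\pi$ and $j$ such that $\pi$ is an idempotent with image $\ker d$, $j$ induces $\beta$, and $d+j\pi$ is an automorphism. We then put $\sign(d,\beta):=\sign(d+j\pi)$.

\begin{lemma}\label{choice-lem}
The value $\sign(d,\beta)$ does not depend on $\pi$ or $j$. If $Ud=d'V$ for automorphisms $U$ and $V$ of sign $1$, then $\sign(d',U\beta V^{-1})=\sign(d,\beta)$.
\end{lemma}

\begin{proof}
Let $\pi',j'$ be a second choice. Then $(\pi'-\pi)^2=0$ and $d+j\pi'=(d+j\pi)(1+\pi'-\pi)$. Put $h=(d+j\pi')^{-1}(j'-j)\pi'$. Since $(j'-j)\pi'$ takes values in $\im d$, we have $\beta\pi'h=0$. Hence $\pi'h=0$ and $h^2=0$. As $d+j'\pi'=(d+j\pi')(1+h)$, the first assertion follows. For the second, use $V\pi V^{-1}$ and $UjV^{-1}$.
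\end{proof}

Let $E$ be as in Section~5, with $\kk=\C$. Put $B_E:=S_ER_E=R_E+S_E$ and $H_E:=\bigoplus_{v}vB_Ev$. Polarize $H_E$ by letting $H_E^0=\ell_E$ and letting $H_E^+$ be the span of the closed paths of positive length. Define
$$\Phi_E(b):=\sum_{e\in E^1}e^*be,\qquad d_E:=1-\Phi_E.$$
Then $\Phi_E$ preserves the three summands. It acts by $A_E$ on $H_E^0$, and it rotates closed paths. Suppose $\Delta(E)\ne0$. Then $H_E=\ker d_E\oplus\im d_E$, and each of $\ker d_E$ and $\coker d_E$ is the direct sum of a \emph{positive part}, coming from $H_E^+$, and its adjoint. Call a linear isomorphism between two such spaces \emph{positive} if it commutes with the involutions and maps positive part into, and hence onto, positive part.

Positive isomorphisms $\beta:\ker d_E\to\coker d_E$ exist, since the quotient map is one. For any such $\beta$ we can choose $\pi$ and $j$ preserving $H_E^+$ and vanishing on $H_E^0$. Therefore
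\begin{equation}\label{sign-eq}
\sign(d_E,\beta)=\sign\Delta(E)\qquad\text{for every positive }\beta.
\end{equation}

\subsection{Invariance of the sign}

\begin{theorem}\label{sign-thm}
Let $E$ and $F$ be purely infinite simple graphs of finite type. If $L_\C(E)$ and $L_\C(F)$ are stably $*$-isomorphic, then $\Delta(E)=\Delta(F)$.
\end{theorem}

\begin{proof}
The group $K_0$ determines $|\Delta|$, so we may assume $\Delta(E)\Delta(F)\ne0$ and compare signs. Replace the graphs by their cores. The two algebras are corners of one simple $*$-algebra, so we may take the algebra $\cL$ of Section~5 to be a $*$-algebra in which $p$ and $q$ are projections. Take $N$ from Proposition~\ref{bimodule-prop} with $\Sigma=\{\xi_a^*\}$. Since $N^*\subseteq\sum_aS_E\xi_a^*$, we have $N^*N\subseteq B_E$.

Decomposing each projective module $Nw$, for $w\in E^0$, we write $N=\bigoplus_iR_Fn_i$. Here $n_i=v_in_iw_i$ with $v_i\in F^0$ and $w_i\in E^0$, and $x\mapsto xn_i$ is injective on $R_Fv_i$. Let $\bn$ be the column $(n_i)$. For $x\in R_E$, define a matrix $X_x$ with entries in $v_iR_Fv_j$ by $\bn x=X_x\bn$. Then $X_{xy}=X_xX_y$. By Proposition~\ref{bimodule-prop}(iii),
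\begin{equation}\label{contract}
X_\alpha\text{ has entries in }I_F^{\lfloor|\alpha|/t\rfloor}\text{ for every path $\alpha$ in $E$.}
\end{equation}
Let $\widetilde H$ be the space of matrices $b$ with $b_{ji}\in v_jB_Fv_i$, and with $b_{ji}=0$ unless $w_i=w_j$. Its involution is the adjoint, and $\widetilde H^+$ and $\widetilde H^0$ consist of the matrices over $I_F$ and $\ell_F$. Put $\widetilde\Phi(b)=\sum_{e\in E^1}X_e^*bX_e$ and $\widetilde d=1-\widetilde\Phi$.

\smallskip\noindent\underline{Step 1}: We compare $d_F$ with $\widetilde d$. For either graph, the sequence of $R$--$S$-bimodules
\begin{equation}\label{cohn}
0\to R\otimes_\ell S\xrightarrow{\ \partial\ }R\otimes_\ell S\to L\to0,\qquad\partial(x\otimes y)=x\otimes y-\sum_exe\otimes e^*y,
\end{equation}
is exact. Indeed, it is the presentation of $L$ as a quotient of the Cohn path algebra \cite[\S1.5]{AAS}. Tensor the sequence for $E$ with $N$ on the left and $N^*$ on the right. By Proposition~\ref{bimodule-prop}(ii) it stays exact, and its last term becomes $P\otimes_{L_E}P^*=L_F$. We thus have two resolutions by finitely generated projective $R_F$--$S_F$-bimodules,
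$$0\to Y\xrightarrow{\partial}Y\xrightarrow{\epsilon}L_F\to0,\qquad0\to Y'\xrightarrow{\partial'}Y'\xrightarrow{\epsilon'}L_F\to0,$$
where $Y=R_F\otimes_{\ell_F}S_F$ and $Y'=N\otimes_{\ell_E}N^*$. All maps commute with the involution $(x\otimes y)^*=y^*\otimes x^*$.

Choose bimodule maps $f$ and $g$ with $\epsilon'f=\epsilon$ and $\epsilon g=\epsilon'$. By averaging, we may assume that they commute with the involutions. The automorphism
$$U=\begin{pmatrix}1&0\\f&1\end{pmatrix}\begin{pmatrix}1&-g\\0&1\end{pmatrix}$$
of $Y\oplus Y'$ satisfies $(0,\epsilon')U=(\epsilon,0)$. So there is a unique automorphism $V$ with $U(\partial\oplus1)=(1\oplus\partial')V$, and $V$ commutes with the involution.

Grade $Y\oplus Y'$ by giving weight $0$ to the generators $v\otimes v$ and $n_i\otimes n_j^*$, and weight $1$ to both the edges and the ghost edges of $F$. A bimodule endomorphism $W$ is a finite sum of maps $W_i$ raising weight by $i\ge0$, and $W\mapsto W(z):=\sum z^iW_i$ is a ring homomorphism. We have $\partial(0)=1$, and $\partial'(0)$ is unipotent by \eqref{contract}. Hence $V(0)=(1\oplus\partial'(0))^{-1}U(0)$ is a product of unipotents.

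Now apply the functor
$$\cH(Z):=(Z\otimes_\C B_F)/\langle xzy\otimes b-z\otimes ybx:x\in R_F,\ y\in S_F\rangle.$$
It takes $R_Fv\otimes v'S_F$ to $v'B_Fv$. So it takes $(Y,\partial)$ to $(H_F,d_F)$, and it takes $(Y',\partial')$ to $(\widetilde H,\widetilde d)$, with $(n_i\otimes n_j^*)\otimes b$ corresponding to the entry $b$ in position $(j,i)$. A bimodule map becomes a matrix of finite sums of maps $b\mapsto ybx$. If it commutes with the involutions, it therefore becomes a morphism of polarized spaces, by \eqref{deep}. Lemma~\ref{homotopy-lem} gives
\begin{equation}\label{link1}
\cH(U)(d_F\oplus1)=(1\oplus\widetilde d)\cH(V),\qquad\sign\cH(U)=\sign\cH(V)=1.
\end{equation}

\smallskip\noindent\underline{Step 2}: We compare $\widetilde d$ with $d_E$. Define $\mu(b)=\bn^*b\,\bn$. Since $N^*B_FN=N^*N\subseteq B_E$, this maps $\widetilde H$ to $H_E$. It is a morphism because $\mu(\widetilde H^+)\subseteq\sum_jn_j^*P_{\ge0}$. Also $\mu\widetilde\Phi=\Phi_E\mu$.

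Since $N\supseteq P_n$, the left ideal $p\cL qN$ of $L_E$ contains every path of length $n$, and hence every vertex. So there is a row $\bu$ over $p\cL q$ with $\bu\bn=p$. By \eqref{deep} and \eqref{contract}, we can choose $m\ge1$ such that $\bn\bu X_\alpha$ and $\bu^*\bu X_\alpha$ have entries in $R_F$ whenever $|\alpha|\ge m$. For these $\alpha$ we have $\bn\bu X_\alpha\bn=\bn\alpha=X_\alpha\bn$, so the independence of the $n_i$ gives $\bn\bu X_\alpha=X_\alpha$. For $x\in R_E$ it follows that
$$x\bu X_\alpha=\bu\bn x\bu X_\alpha=\bu X_x\bn\bu X_\alpha=\bu X_{x\alpha}.$$
For $b\in H_E$ define
$$\lambda(b)=\sum_{|\alpha|=m}(\bu X_\alpha)^*\,b\,(\bu X_\alpha).$$
If $b\in R_E$, then $\lambda(b)=\sum X_\alpha^*(\bu^*\bu X_{b\alpha})$, and the matrices in parentheses have entries in $R_F$. As $\lambda$ commutes with the involutions, it is a morphism $H_E\to\widetilde H$. The identities above give
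$$\lambda\Phi_E=\widetilde\Phi\lambda,\qquad\mu\lambda=\Phi_E^m,\qquad\lambda\mu=\widetilde\Phi^m.$$
Put $\sigma(x)=1+x+\cdots+x^{m-1}$, and on $\widetilde H\oplus H_E$ define
$$U'=\begin{pmatrix}1&0\\\mu&1\end{pmatrix}\begin{pmatrix}1&-\lambda\\0&1\end{pmatrix},\qquad
V'(z)=\begin{pmatrix}1-z\widetilde\Phi&-z^m\lambda\\\mu&\sigma(z\Phi_E)\end{pmatrix}.$$
Then $V'(0)$ is unipotent, and $V'(z)$ has inverse $\left(\begin{smallmatrix}\sigma(z\widetilde\Phi)&z^m\lambda\\-\mu&1-z\Phi_E\end{smallmatrix}\right)$. By multiplication and Lemma~\ref{homotopy-lem},
\begin{equation}\label{link2}
U'(\widetilde d\oplus1)=(1\oplus d_E)V'(1),\qquad\sign U'=\sign V'(1)=1.
\end{equation}

\smallskip\noindent\underline{Step 3}: Equations \eqref{link1} and \eqref{link2} give isomorphisms $\ker d_F\to\ker d_E$ and $\coker d_F\to\coker d_E$, induced by $\mu\cH(V_{21})$ and $\mu\cH(f)$. We show that they are positive.

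Tensor the standard resolution
$$0\to R_E\otimes_{\ell_E}\C E^1\otimes_{\ell_E}R_E\to R_E\otimes_{\ell_E}R_E\to R_E\to0$$
with $\cL p$ on the left and $p\cL$ on the right. It stays exact, because it splits as a sequence of left modules and $p\cL$ is flat over $R_E$. Using $\C E^1\otimes_{\ell_E}p\cL\cong p\cL$, we obtain a projective bimodule resolution $\mathbf K_E$ of $\cL$. Both of its terms are $\cL p\otimes_{\ell_E}p\cL$, and its differential is given by the formula in \eqref{cohn}. So $HH_1(\cL)$ and $HH_0(\cL)$ are the kernel and cokernel of $1-\Phi_E$ on $\bigoplus_vvL_Ev$. By \eqref{deep}, $\Phi_E$ is locally nilpotent on the quotient of this space by $H_E$. Hence
$$HH_1(\cL)=\ker d_E,\qquad HH_0(\cL)=\coker d_E.$$
The homology $HH_*(R_E)$ is computed by the subcomplex $H_E^+\to H_E^0\oplus H_E^+$. So its image in $HH_*(\cL)$ is exactly the positive part. The same statements hold for $F$.

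The pair $(V_{21},f)$, followed by the natural map $Y'\to\cL p\otimes_{\ell_E}p\cL$, extends to a map of resolutions $\mathbf K_F\to\mathbf K_E$ over the identity of $\cL$. Thus our two isomorphisms are the identity maps of $HH_1(\cL)$ and $HH_0(\cL)$. Now bimodules that are finitely generated projective on the right induce maps on Hochschild homology, compatibly with tensor products \cite{Ke}. Since $N\otimes_{R_E}p\cL\cong q\cL$, the map $HH_*(R_F)\to HH_*(\cL)$ factors through $HH_*(R_E)\to HH_*(\cL)$. This proves positivity.

\smallskip
Finally, choose a positive $\beta:\ker d_F\to\coker d_F$. By Step~3, it is carried to a positive $\beta':\ker d_E\to\coker d_E$. Apply Lemma~\ref{choice-lem} on $H_F\oplus\widetilde H\oplus H_E$ to \eqref{link1} and \eqref{link2}. We get $\sign(d_F,\beta)=\sign(d_E,\beta')$, and the theorem follows from \eqref{sign-eq}.
\end{proof}

\begin{corollary}
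The algebras $L_2$ and $L_{2-}$ are not stably $*$-isomorphic over $\C$, nor over any unital subring of $\C$ that is closed under conjugation.
\end{corollary}

\begin{proof}
Extend scalars to $\C$. The determinants are $-1$ and $1$.
\end{proof}

\begin{theorem}\label{complete-thm}
Let $E$ and $F$ be any purely infinite simple graphs. Then $L_\C(E)$ and $L_\C(F)$ are stably $*$-isomorphic if and only if their $K_0$-groups are isomorphic and one of the following holds:
\begin{itemize}
\item[(i)] both graphs have infinite type and $\kappa(E)=\kappa(F)$;
\item[(ii)] both graphs have finite type and $\Delta(E)=\Delta(F)$.
\end{itemize}
\end{theorem}

\begin{proof}
Necessity follows from Lemma~\ref{invariants-lem} and Theorem~\ref{sign-thm}, and sufficiency in case (i) is Corollary~\ref{KP-cor}. In case (ii) we argue as in \cite{ALPS}. The cores have isomorphic groups $\coker(I-A)$ and equal determinants, so they are flow equivalent \cite{Fr}. By \cite{PS}, their matrices are joined by finitely many reroutings, exchanges $XY\leftrightarrow YX$ of nonnegative factors, and inverses of these. Lemma~\ref{moves-lem}(a) covers reroutings, and it shows that $XY\approx\left(\begin{smallmatrix}0&X\\Y&0\end{smallmatrix}\right)\approx YX$. Now apply Lemma~\ref{iso-lem}.
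\end{proof}

\section{The Sign of the Determinant over Arbitrary Fields}

For a finite-dimensional algebra $\Gamma$, the \emph{Cartan matrix} $C_\Gamma$ records the multiplicities of the simple modules in the indecomposable projective modules. The Cartan determinant conjecture asserts that $\det C_\Gamma=1$ whenever $\Gamma$ has finite global dimension.

\begin{theorem}\label{cartan-thm}
Let $\kk$ be any field, and let $E$ and $F$ be purely infinite simple graphs of finite type with $L_\kk(E)$ Morita equivalent to $L_\kk(F)$. Then there is a finite-dimensional $\bar\kk$-algebra $\Gamma$ of finite global dimension such that $\Delta(E)=\det(C_\Gamma)\,\Delta(F)$.
\end{theorem}

\begin{proof}
By Lemma~\ref{invariants-lem}, we may assume that $\kk=\bar\kk$ and that we are in the setting of Section~5.

\smallskip\noindent\underline{Step 1}: We place both path algebras in one algebra. Apply Proposition~\ref{bimodule-prop} in both directions to obtain $M\subseteq p\cL q$ and $N\subseteq q\cL p$. Choose $M$ first. Taking $\Sigma$ to be a set of left generators, choose $N$ with $MN\subseteq R_E$, and then shrink $M$ so that $NM\subseteq R_F$. Then
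$$\cO:=R_E\oplus M\oplus N\oplus R_F$$
is a subalgebra of $\cL$. Since $MNL_E=L_E$, \eqref{deep} shows that $MN$ contains a power of $I_E$. By Proposition~\ref{bimodule-prop}(ii), $M\otimes_{R_F}N$ embeds in $M\otimes_{R_F}P=L_E$. The same holds with the graphs exchanged. So for $\eps\in\{p,q\}$, multiplication $\cO\eps\otimes_{\eps\cO\eps}\eps\cO\to\cO$ is injective with finite-dimensional cokernel.

Let $G$ be a finite direct sum of right ideals containing $\cO q\cO$, one of which is $\cO$. Then $G\eps$ is finitely generated and projective over the hereditary algebra $\eps\cO\eps$. Since $\eps\cO$ is flat on the left, $G\eps\cO\cong G\eps\otimes_{\eps\cO\eps}\eps\cO$. Hence $G\eps\cO$ is a summand of a finite sum of copies of $\eps\cO$. It has finite codimension in $G$, because $MN$ and $NM$ contain powers of $I_E$ and $I_F$.

Put $\Lambda=\End_\cO(G)$, which contains $\cO$ as a corner. The ideal $\Lambda\eps\Lambda=\Hom_\cO(G,G\eps\cO)$ is a finitely generated projective right $\Lambda$-module. The algebra $\Gamma_\eps:=\Lambda/\Lambda\eps\Lambda$ acts faithfully on $G/G\eps\cO$, so it is finite-dimensional. Since $\Lambda\eps\Lambda$ is idempotent and projective, $\Ext^*_\Lambda$ and $\Ext^*_{\Gamma_\eps}$ agree on $\Gamma_\eps$-modules.

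\smallskip\noindent\underline{Step 2}: We choose $G$ so that $\Gamma_q$ has finite global dimension and Cartan determinant $1$, by adapting a construction of Iyama \cite{Iy}. Let $G_0=\cO$. Given $G_i$, put $\bar G_i=G_i/\cO q\cO$, and let $\Omega_i$ be the image of $\End_\cO(G_i)$ in $\End(\bar G_i)$. Define $G_{i+1}$ by $\bar G_{i+1}=\rad(\Omega_i)\bar G_i$. Then $\bar G_s=0$ for some $s$, and we take $G=G_0\oplus\cdots\oplus G_s$.

Consider the summands of $\bar G=\bigoplus\bar G_i$ cut out by idempotents of $\Gamma_q$, with morphisms given by elements of $\Gamma_q$. The \emph{level} of an indecomposable $X$ is the largest $i$ for which $X$ is isomorphic to a summand $\eta\bar G_i$, with $\eta\in\Omega_i$ idempotent. The proper submodule $X'=\eta\bar G_{i+1}$ is a sum of indecomposables of higher level. An indecomposable $Z$ of level at least $i$ is spanned by images of morphisms from $\bar G_i$. If $Z\to X$ is not an isomorphism, then no composite $\bar G_i\to Z\to X$ is a split epimorphism, so each lies in $\eta\rad(\Omega_i)$. Thus $Z\to X$ factors, uniquely, through $X'$.

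Delete the vertices of $\Gamma_q$ one at a time, in order of increasing level. When $X$ is deleted, its simple module has the projective resolution $0\to\Hom(-,X')\to\Hom(-,X)$. Deleting a vertex whose simple module has projective dimension at most $1$ changes neither the Cartan determinant nor the finiteness of the global dimension (see \cite{Za,Iy}). So $\Gamma_q$ has the required properties.

\smallskip\noindent\underline{Step 3}: We compute one Euler form in two ways. Let $\cN$ be the category of finite-dimensional right $\Lambda$-modules $Z$ such that $Zp$ is killed by a power of $I_E$. If $ZpI_E^a=0$, then $ZqI_F^{ta}NM=0$ by Proposition~\ref{bimodule-prop}(iii). By symmetry, $\cN$ is equally defined by requiring that $Zq$ be killed by a power of $I_F$.

Fix $\eps$, and let $v$ be a vertex of the corresponding graph. The edges leaving $v$ define an injection $\bigoplus_{s(e)=v}r(e)\cO\to v\cO$. Its cokernel is finite-dimensional, because $\eps\cO$ is finitely generated on the left. Applying $\Hom_\cO(G,-)$ gives an exact sequence
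$$0\to\bigoplus_{s(e)=v}r(e)\Lambda\to v\Lambda\to Z_v\to0,$$
where $Z_v$ is finite-dimensional and $Z_v\eps$ is the simple module at $v$. So all but one of the composition factors of $Z_v$ are $\Gamma_\eps$-modules. The remaining factors, as $v$ varies, are exactly the other simple objects of $\cN$. Hence the $Z_v$ and the simple $\Gamma_\eps$-modules form a basis of $K_0(\cN)$.

Taking $\eps=q$ and using Steps~1 and~2, we see that every object of $\cN$ has a finite resolution by finitely generated projective $\Lambda$-modules. Therefore $\Gamma_p$ has finite global dimension, and the Euler form $\chi=\sum_i(-1)^i\dim\Ext^i_\Lambda$ is defined on $K_0(\cN)$. We have
$$\chi(Z_v,Z)=\dim Zv-\sum_{s(e)=v}\dim Zr(e).$$
In either basis, the matrix of $\chi$ is thus block triangular. One diagonal block is $I-A$ for the corresponding graph, and the other is $C_{\Gamma_\eps}^{-1}$ up to transposition. The determinant of an integral bilinear form does not depend on the basis, so
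$$\Delta(E)/\det C_{\Gamma_p}=\Delta(F)/\det C_{\Gamma_q}=\Delta(F).$$
Take $\Gamma=\Gamma_p$, or $\Gamma=\kk$ if $\Gamma_p=0$.
\end{proof}

\begin{corollary}
Assume the Cartan determinant conjecture over $\bar\kk$. Then the conditions in Theorem~\ref{complete-thm} characterize Morita equivalence of the rings $L_\kk(E)$ and $L_\kk(F)$, for all purely infinite simple graphs $E$ and $F$. In particular, $L_2$ and $L_{2-}$ are then not Morita equivalent over $\kk$.
\end{corollary}

\begin{proof}
The conditions are necessary by Lemma~\ref{invariants-lem} and Theorem~\ref{cartan-thm}. The proof of sufficiency in Theorem~\ref{complete-thm} applies over any field.
\end{proof}

\end{document}
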